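\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sY}{\mathsf Y}
\DeclareMathOperator{\Tr}{Tr}
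\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Cantor spectrum and periodic potentials]{Cantor spectrum and periodic potentials in the Hofstadter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger operator on the square lattice with a constant magnetic field and a periodic potential. For every such potential, we prove that the spectrum is a Cantor set for a dense $G_\delta$ set of fluxes. If the potential is invariant under a quarter turn, the spectrum has moreover Hausdorff dimension zero for a dense $G_\delta$ set of fluxes. The potential is not assumed to be small or generic. Both results extend to the triangular lattice and to a class of finite range operators.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

An electron in a planar crystal under a constant magnetic field has a band spectrum when the flux through a cell is rational. Azbel \cite{Az} predicted that the bands break up indefinitely at irrational flux. Hofstadter \cite{Ho} displayed this numerically for Harper's operator, the magnetic Laplacian on $\Z^2$. The proposed mechanism is semi-classical. Near a rational flux, the electron follows the Fermi curves of the magnetic Bloch bands. Closed curves produce narrow bands, whose width is due to tunneling, while open curves produce wide bands and narrow gaps. Wilkinson \cite{Wi} argued that fourfold symmetry should therefore lead to a spectrum of measure zero.

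For Harper's operator and its anisotropic version, the almost Mathieu operator, these predictions are now theorems. Cantor spectrum was obtained for generic pairs of coupling and flux in \cite{BS}, for large classes of fluxes in \cite{CEY,HS3,La,Pu}, and for all irrational fluxes in \cite{AJ}. In the isotropic case the spectrum has measure zero \cite{La,AK}, and Last and Shamis \cite{LS} proved that its Hausdorff dimension vanishes for a dense $G_\delta$ set of fluxes. Results on the measure and the dimension are also available for graphene \cite{BHJ} and for the extended Harper model \cite{AJM,BJK}.

There has been much recent progress on scalar quasi-periodic Schr\"odinger operators with analytic potentials. Cantor spectrum is known in the regime of positive Lyapunov exponent \cite{GS,HSY,GJY2}, for an open set of potentials \cite{GJY1}, and for typical potentials at each irrational frequency \cite{LYZ}. It does not hold for all non-constant analytic potentials, by an example of Argentieri and Avila (see \cite{LYZ}).

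All these works concern operators that reduce to a scalar equation of second order. This reduction is lost as soon as one adds to Harper's operator an electric potential which is periodic in both variables. One then obtains a quasi-periodic operator on a strip, with as many channels as the period. To our knowledge, the predictions of Azbel and Wilkinson have remained open for a general periodic potential, even for one irrational flux. The obstacle in the semi-classical picture is that Bloch bands might cross along curves. Tunneling would then fail to open a gap, and open curves with different directions could coexist despite the symmetry.

In this paper, we show that such crossings do not occur at a dense set of rational fluxes, whatever the potential (Theorem~\ref{thm:crit}). We deduce both predictions for every periodic potential and generic flux (Theorems~\ref{thm:cantor} and \ref{thm:dim}).

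\subsection{The magnetic lattice operator}

For $n,x\in\R^2$, we write $n^\perp=(-n_2,n_1)$ and $\omega(n,x)=n^\perp\cdot x$. Given a flux $\alpha\in\R$ and $n\in\Z^2$, we introduce the unitary operator in $\ell^2(\Z^2)$
\[
(\sS_\alpha(n)u)(x)=\ee^{\ii\pi\alpha\,\omega(n,x)}u(x-n).
\]
Fix an integer $N\geq1$, and let $\cP$ be the algebra of $N\Z^2$-periodic functions on $\Z^2$, acting by multiplication. For $f\in\cP$, we have
\begin{equation}\label{eq:cov}
\begin{gathered}
\sS_\alpha(n)\sS_\alpha(n')=\ee^{\ii\pi\alpha\,\omega(n,n')}\sS_\alpha(n+n'),\\
\sS_\alpha(n)f\,\sS_\alpha(n)^{-1}=f(\cdot-n).
\end{gathered}
\end{equation}
Our main example is the Hofstadter operator with a real potential $V\in\cP$,
\begin{equation}\label{eq:main}
\sS_\alpha(e_1)+\sS_\alpha(-e_1)+\sS_\alpha(e_2)+\sS_\alpha(-e_2)+V.
\end{equation}

The proofs apply without change to the self-adjoint operators
\[
\sH_\alpha=\sum_{n\in F}h_n\,\sS_\alpha(n),\qquad h_n\in\cP,\quad h_{-n}=\overline{h_n(\cdot+n)},
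\]
where $F=-F$ is a finite subset of $\Z^2$ whose convex hull $\Delta$ has non-empty interior. Throughout the paper, we assume that:
\begin{enumerate}[\rm(A1)]
\item the only points of $F$ on $\partial\Delta$ are the vertices, and $h_n$ is a non-zero constant when $n$ is a vertex;
\item if $P,Q$ are adjacent vertices of $\Delta$, then $\omega(P,Q)$ is coprime to $N$.
\end{enumerate}
These conditions hold for \eqref{eq:main}. They also hold for arbitrary non-zero constant hoppings on the square lattice, and on the triangular lattice, where $F=\{0,\pm e_1,\pm e_2,\pm(e_1+e_2)\}$. Nothing is required of the potential $h_0=V$. We denote the spectrum of $\sH_\alpha$ by $\Sigma_\alpha$.

\subsection{Rational flux and Bloch bands}

We call a rational number $\alpha=p/q$, in lowest terms, \emph{admissible} if $N^2$ divides $q$ and $q$ is coprime to $\omega(P,Q)$ for all adjacent vertices $P,Q$. For the square and triangular lattices, the second condition is automatic.

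At an admissible flux, Floquet theory reduces $\sH_\alpha$ to $q\times q$ matrices $\sM(k)$, which are Hermitian for $k\in\R^2$ and are defined in \eqref{eq:M} below. We put
\[
D(k,E)=\det\bigl(E-\sM(k)\bigr).
\]

\begin{theorem}\label{thm:crit}
Suppose that $\alpha$ is admissible. Then the system
\[
D=\partial_{k_1}D=\partial_{k_2}D=0
\]
has finitely many solutions $(k,E)\in(\C/2\pi\Z)^2\times\C$. In particular, for all but finitely many $k\in(\R/2\pi\Z)^2$, the eigenvalues of $\sM(k)$ are simple and have non-zero gradient.
\end{theorem}

The flux matters here. If $\alpha=0$ and $V=0$ is viewed as $N\Z^2$-periodic with $N\geq2$, the folded bands do cross along lines.

\subsection{Irrational flux and Cantor spectrum}

By a Cantor set, we mean a non-empty compact set with no interior point and no isolated point.

\begin{theorem}\label{thm:cantor}
Suppose that {\rm(A1)} and {\rm(A2)} hold. Then there is a dense $G_\delta$ set of $\alpha\in\R$ for which $\Sigma_\alpha$ is a Cantor set. In particular, this holds for the operator \eqref{eq:main} with any real periodic potential $V$.
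\end{theorem}

We say that $\sH_\alpha$ has a \emph{rotation symmetry} if there are $g\in\mathrm{SL}_2(\Z)$ of order $3$, $4$ or $6$, and $c\in\Z^2$, such that $gF=F$ and
\begin{equation}\label{eq:rot}
h_{gn}(gx+c)=h_n(x)\qquad(n\in F,\ x\in\Z^2).
\end{equation}
For \eqref{eq:main}, this means that $V$ is invariant under a quarter turn about a site or about the center of a cell.

\begin{theorem}\label{thm:dim}
Suppose in addition that $\sH_\alpha$ has a rotation symmetry. Then there is a dense $G_\delta$ set of $\alpha\in\R$ for which $\Sigma_\alpha$ is a Cantor set of Hausdorff dimension zero and the spectrum of $\sH_\alpha$ is purely singular continuous.
\end{theorem}

\begin{remark}~
\begin{enumerate}[i)]
\item For \eqref{eq:main} with $V=0$, the statement on the dimension is the theorem of Last and Shamis \cite{LS}. The symmetry cannot be omitted, since the non-critical almost Mathieu operator has a spectrum of positive measure \cite{AK}.
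\item If $V$ depends on one variable, Theorem~\ref{thm:cantor} gives Cantor spectrum at generic frequency for the almost Mathieu operator with any non-zero coupling and any periodic background. These operators were studied in \cite{DFG}.
\item The set of fluxes depends on the operator and is obtained by Baire's theorem. We do not prove the conclusions for almost every $\alpha$, nor for a prescribed irrational $\alpha$.
\end{enumerate}
\end{remark}

\subsection{Organization}

Section~\ref{sec:bloch} introduces the Bloch matrices and an algebra in which different fluxes can be compared. Theorem~\ref{thm:crit} is proved in Section~\ref{sec:crit}. In Section~\ref{sec:sc}, we show that near an admissible flux the bands are almost constant in the direction of the open Fermi curves. When all curves are closed, this gives Theorem~\ref{thm:dim}, as explained in Section~\ref{sec:closed}. In Section~\ref{sec:open}, we remove the open curves by successive changes of the flux and prove Theorem~\ref{thm:cantor}.

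\section{The Bloch matrices}\label{sec:bloch}

\subsection{Floquet decomposition}

We first check that there are enough admissible fluxes. Let $\alpha_0\in\R$, let $\ell$ be a large prime and put $q=N^2\ell$. The interval $(q\alpha_0,q\alpha_0+2N]$ contains two integers congruent to $1$ modulo $N$, and at least one of them, say $p$, is not divisible by $\ell$. By (A2), $p/q$ is admissible. We thus obtain a sequence of admissible fluxes with
\begin{equation}\label{eq:approx}
\alpha=p/q,\qquad q\to\infty,\qquad 0<\alpha-\alpha_0\leq 2N/q,
\end{equation}
which we call an \emph{approximating sequence} for $\alpha_0$.

The magnetic translations $\sT(n)=\sS_{-\alpha}(n)$ commute with all $\sS_\alpha(n')$. They commute with $\cP$, and hence with $\sH_\alpha$, when $n\in N\Z^2$.

Let $\alpha=p/q$ be admissible, and put
\[
b=q/N,\qquad \Gamma=(2\pi/b)\Z^2 .
\]
Then $N$ divides $b$, and $\sT(Ne_1)$ commutes with $\sT(be_2)$. The sequences $u:\Z^2\to\C$ fixed by these two operators form a space $\cH$ of dimension $Nb=q$, which we equip with the $\ell^2$ norm over a period cell. Let $\sR(n)$ and $\hat f$ be the restrictions to $\cH$ of $\sS_\alpha(n)$ and of $f\in\cP$. They satisfy \eqref{eq:cov}, and $\|\hat f\|=\|f\|_\infty$.

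On the sequences $\ee^{-\ii k\cdot x}u(x)$ with $u\in\cH$, the operator $\sH_\alpha$ acts by
\begin{equation}\label{eq:M}
\sM(k)=\sum_{n\in F}\ee^{\ii k\cdot n}\,\hat h_n\sR(n).
\end{equation}
We denote the eigenvalues of $\sM(k)$, for real $k$, by $E_1(k)\leq\dots\leq E_q(k)$. By Floquet theory, $\Sigma_\alpha$ is the union of the ranges of the functions $E_j$. We leave the dependence of $b,\Gamma,\sM,D,E_j$ on $\alpha$ implicit when no confusion can arise.

The unitary matrices $\sR(e_1)$ and $\sR(e_2)$ have size $q$ and commute up to the primitive $q$-th root of unity $\ee^{2\ii\pi\alpha}$. Up to phases, they are therefore the clock and shift matrices. In particular, a matrix that commutes with every $\sR(n)$ is scalar.

\subsection{Periodicity and symmetry}

\begin{lemma}\label{lem:per}
The function $D(\cdot,E)$ is a $\Gamma$-periodic trigonometric polynomial with frequencies in $b(N\Delta\cap\Z^2)$. If \eqref{eq:rot} holds, there is $k_0\in\R^2$ such that
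\[
D\bigl((g^{T})^{-1}k,E\bigr)=D(k+k_0,E).
\]
\end{lemma}

\begin{proof}
For $n\in N\Z^2$, we have $\sR(n)\sM(k)\sR(n)^{-1}=\sM(k+2\pi\alpha n^\perp)$. Thus $D$ is periodic under $(2\pi p/b)\Z^2$ and $2\pi\Z^2$, and these lattices generate $\Gamma$. Its frequencies lie in $q\Delta$, which proves the first statement.

Suppose now that \eqref{eq:rot} holds, and put $\gamma(x)=gx+c$. The matrices $\sR'(n)=\sR(gn)$ and $\mu(f)=\widehat{f\circ\gamma^{-1}}$ again satisfy \eqref{eq:cov}. By the uniqueness of the clock and shift matrices, after a unitary conjugation we have $\sR'(n)=\ee^{\ii k_0\cdot n}\sR(n)$ for some real $k_0$.

If $\chi$ is a character of $\Z^2/N\Z^2$, then $\mu(\chi)\hat\chi^{-1}$ commutes with all $\sR(n)$. It is thus a scalar, which depends multiplicatively on $\chi$ and hence equals $\chi(-n_0)$ for some $n_0\in\Z^2$. This means that $\mu(f)=\sR(n_0)\hat f\,\sR(n_0)^{-1}$ for all $f$. A further conjugation by $\sR(n_0)^{-1}$ gives $\mu(f)=\hat f$ and only changes $k_0$.

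Consequently, $\sum_n\ee^{\ii k\cdot n}\mu(h_n)\sR'(n)$ is unitarily equivalent to $\sM(k+k_0)$. By \eqref{eq:rot}, this sum equals $\sM((g^T)^{-1}k)$.
\end{proof}

\subsection{Varying the flux}\label{subsec:alg}

We use the algebraic framework of Bellissard \cite{Be}. Let $\cA$ be the Banach space of families $a=(a_n)_{n\in\Z^2}$ in $\cP$ with
\[
\|a\|=\sum_n\|a_n\|_\infty<\infty .
\]
Put $\Op_\alpha(a)=\sum_na_n\sS_\alpha(n)$, so that $\sH_\alpha=\Op_\alpha(h)$. The map $\Op_\alpha$ is injective, and composition of operators corresponds to the product
\[
(a*_\alpha a')_n=\sum_{l+l'=n}\ee^{\ii\pi\alpha\,\omega(l,l')}a_l\,a'_{l'}(\cdot-l).
\]
This product makes $\cA$ a unital Banach algebra, and it is jointly continuous in $(\alpha,a,a')$. We also define
\[
\tau(a)=\text{mean value of }a_0,\qquad(\partial_va)_n=\ii(v\cdot n)a_n .
\]

\begin{lemma}\label{lem:open}
The set of $(\alpha,a)$ such that $a$ is invertible for $*_\alpha$ is open, and the inverse is continuous on this set. The set $\{(\alpha,E):E\notin\Sigma_\alpha\}$ is open in $\R^2$.
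\end{lemma}

\begin{proof}
Let $a'$ be the inverse of $a^0$ for $*_{\alpha_0}$. For $(\alpha,a)$ near $(\alpha_0,a^0)$, both $a*_\alpha a'$ and $a'*_\alpha a$ are within $1/2$ of the unit. The first statement follows by a Neumann series.

If $E\notin\Sigma_\alpha$, the resolvent has an exponentially decaying kernel by the Combes--Thomas estimate, and it commutes with $\sT(N\Z^2)$. It is therefore in $\Op_\alpha(\cA)$. So $E\notin\Sigma_\alpha$ if and only if $h-E$ is invertible for $*_\alpha$.
\end{proof}

For admissible $\alpha$, we associate with $a\in\cA$ its \emph{symbol}
\[
\sM_a(k)=\sum_n\ee^{\ii k\cdot n}\,\hat a_n\sR(n)\qquad(k\in\R^2).
\]
The map $a\mapsto\sM_a$ is an injective homomorphism for $*_\alpha$. With $\langle\cdot\rangle$ denoting the mean over $k\in(\R/2\pi\Z)^2$, we have
\begin{equation}\label{eq:trace}
\|\sM_a(k)\|\leq\|a\|,\qquad \tau(a)=q^{-1}\langle\Tr\sM_a\rangle .
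\end{equation}

Let $\cC$ be the set of continuous $2\pi\Z^2$-periodic matrix functions whose $n$-th Fourier coefficient belongs to $\hat\cP\,\sR(n)$ for every $n$. This is a unital $C^*$-algebra, so it is stable under inversion and under functional calculus. Every smooth $A\in\cC$ is the symbol of some $a\in\cA$, with $\|a\|\leq C\|A\|_{C^3}$.

Moreover, $\cC$ contains all continuous $\Gamma$-periodic scalar functions. Indeed, let $n\in\Z^2$ and $\chi(x)=\ee^{2\ii\pi p\,\omega(n,x)/N}$. Conjugation by $\sR(bn)$ and conjugation by $\hat\chi$ both multiply $\sR(l)$ by $\chi(l)$. Hence $\hat\chi^{-1}\sR(bn)$ is a non-zero scalar.

\subsection{Absence of eigenvalues}

The next lemma follows by the argument of Delyon and Souillard \cite{DS}.

\begin{lemma}\label{lem:noev}
For every $\alpha\in\R$, the operator $\sH_\alpha$ has no eigenvalues. In particular, $\Sigma_\alpha$ has no isolated points.
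\end{lemma}

\begin{proof}
Choose a vertex $P$ and a linear form $\lambda$ with $\lambda(P)>\lambda(n)$ for all $n\in F\setminus\{P\}$; then $\lambda(P)>0$. Let $B$ be a square of side $L$. Suppose that $\sH_\alpha u=Eu$, and that $u$ vanishes on the boundary layer of $B$ of width $2\max_F|n|$.

Then $u=0$ on $B$. Otherwise, take a point $x$ that maximizes $\lambda$ on $B\cap\operatorname{supp}u$. The equation at $x+P$ reduces to $h_Pu(x)=0$, a contradiction.

If $\Pi$ is the orthogonal projection on $\ker(\sH_\alpha-E)$, it follows that $\mathbf 1_B\Pi\mathbf 1_B$ has rank $\cO(L)$, and hence trace $\cO(L)$. The diagonal of $\Pi$ is non-negative and periodic, so it vanishes.
\end{proof}

\section{Critical points of the bands}\label{sec:crit}

\subsection{Proof of Theorem~\ref{thm:crit}}

We show that there are no critical points at infinity. This way of studying Bloch varieties through the faces of a Newton polytope is well established; see Faust and Sottile \cite{FS}. At an admissible flux, the leading terms can be computed and do not involve the potential.

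Put $z=(\ee^{\ii k_1},\ee^{\ii k_2})$, and consider the homogeneous polynomial of degree $q$
\[
G(\lambda,c)=\det\Bigl(\lambda-\sum_{n\in F}c_n\hat h_n\sR(n)\Bigr),\qquad c=(c_n)_{n\in F}.
\]
The system in the theorem reads
\begin{equation}\label{eq:sys}
G=0,\qquad\sum_{n\in F}\Bigl(c_n\frac{\partial G}{\partial c_n}\Bigr)\,n=0\qquad\text{at }(\lambda,c)=\bigl(E,(z^n)_{n\in F}\bigr).
\end{equation}
Its solutions form an algebraic subset of the affine variety $(\C^*)^2\times\C$. A compact affine algebraic set is finite, so it suffices to prove compactness.

Let $\rho=\max_{n\in F}|z^n|$. Since $E$ is an eigenvalue of $\sM(k)$, we have $|E|\leq\|h\|\rho$. If the solution set is not compact, there is therefore a sequence of solutions along which $y=(\log|z_1|,\log|z_2|)$ tends to infinity. Passing to a subsequence, we may assume that
\[
y/|y|\to y_\infty,\qquad \rho^{-1}\bigl(E,(z^n)_{n\in F}\bigr)\to(\lambda,c).
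\]
By homogeneity, $(\lambda,c)$ satisfies the two equations in \eqref{eq:sys}, and $\max|c_n|=1$.

The face of $\Delta$ on which $n\cdot y_\infty$ is maximal is contained in an edge $[P,Q]$. By (A1), every other point of $F$ gives a strictly smaller value of $n\cdot y_\infty$. Thus $c_n=0$ for $n\neq P,Q$.

On the subspace defined by these conditions, $G$ equals
\[
\det\bigl(\lambda-c_Ph_P\sR(P)-c_Qh_Q\sR(Q)\bigr).
\]
Conjugation by $\sR(Q)$ fixes $\sR(Q)$ and multiplies $\sR(P)$ by $\ee^{2\ii\pi\alpha\omega(Q,P)}$. This is a primitive $q$-th root of unity, because $\alpha$ is admissible. The determinant is therefore a polynomial in $c_P^q$, and in the same way in $c_Q^q$. Being homogeneous of degree $q$, it equals
\[
\lambda^q+\kappa_Pc_P^q+\kappa_Qc_Q^q,\qquad\kappa_n=\det(-h_n\sR(n))\neq0 .
\]
The second equation in \eqref{eq:sys} becomes $\kappa_Pc_P^q\,P+\kappa_Qc_Q^q\,Q=0$. Since $P$ and $Q$ are linearly independent, we get $c=0$, a contradiction.

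For the last statement, let $k$ be real. At a multiple eigenvalue, the adjugate of $E-\sM(k)$ vanishes, and so does $\nabla_kD$. At a simple eigenvalue, we have $\partial_ED\neq0$ and $\nabla_kD=-\partial_ED\,\nabla E_j$. \qed

\subsection{Fermi curves}\label{subsec:fermi}

For admissible $\alpha$ and real $E$, we introduce the Fermi curve
\[
\cF(\alpha,E)=\{k\in\R^2/\Gamma:\ D(k,E)=0\}.
\]
We call $E$ \emph{regular} for $\alpha$ if $\nabla_kD\neq0$ on $\cF(\alpha,E)$. By Theorem~\ref{thm:crit}, all but finitely many energies are regular.

For regular $E$, the Fermi curve is a finite union of disjoint embedded circles. We call a component \emph{closed} if it is contractible in $\R^2/\Gamma$, and \emph{open} otherwise. The homology class of an open component is a primitive vector of $\Gamma$. Disjoint curves have intersection number zero, so all open components have the same class up to sign.

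We say that a primitive vector $w\in\Z^2$ is \emph{adapted} to $(\alpha,E)$ if the class of every open component is parallel to $w$. An adapted vector always exists. If all components are closed, every primitive vector is adapted.

\section{Semi-classical analysis near an admissible flux}\label{sec:sc}

As in Helffer and Sj\"ostrand \cite{HS2}, we treat the distance to a rational flux as a semi-classical parameter. We will not need any quantization rule, but only the following estimate.

\begin{proposition}\label{prop:flat}
Suppose that $\alpha_0$ is admissible, that $E_0$ is regular for $\alpha_0$, and that $w$ is adapted to $(\alpha_0,E_0)$. Then there is a compact interval $I_0$, with $E_0$ in its interior, such that the following holds for every $L\geq1$. If $\alpha\neq\alpha_0$ is admissible and close enough to $\alpha_0$, and if $E_j(k)\in I_0$ is a simple eigenvalue of the Bloch matrix at flux $\alpha$, then
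\[
|\partial_wE_j(k)|\leq C_L|\alpha-\alpha_0|^L .
\]
The constant $C_L$ is independent of $\alpha$, $j$ and $k$.
\end{proposition}

Along an approximating sequence, the right-hand side is $\cO(q^{-L})$ for every $L$.

\subsection{Symbolic calculus}

Put $\delta=\alpha-\alpha_0$. We use the index $0$ for the objects attached to $\alpha_0$, and we write $\sM_0(k)=\sum_{n\in F}M_n(k)$ for the decomposition \eqref{eq:M}.

We identify a smooth $A\in\cC_0$ with the element $a\in\cA$ of which it is the symbol at flux $\alpha_0$. Then $*_\alpha$ defines a product $\#$ on such symbols. It differs from the pointwise product by the factor $\ee^{\ii\pi\delta\omega(l,l')}$ on the Fourier modes $l,l'$. Hence
\begin{equation}\label{eq:moyal}
\begin{aligned}
(\sM_0\#A)(k)&=\sum_{n\in F}M_n(k)\,A(k+\pi\delta n^\perp),\\
(A\#\sM_0)(k)&=\sum_{n\in F}A(k-\pi\delta n^\perp)\,M_n(k).
\end{aligned}
\end{equation}

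Fix $k_*\in\R^2$, and let $\varrho(A)$ be the value at $k_*$ of the symbol of $a$ at flux $\alpha$. Then
\[
\begin{gathered}
\varrho(A\#A')=\varrho(A)\varrho(A'),\qquad\|\varrho(A)\|\leq C\|A\|_{C^3},\\
\varrho(\sM_0)=\sM(k_*),\qquad\varrho(\partial_w\sM_0)=\partial_w\sM(k_*),
\end{gathered}
\]
with $C$ independent of $\alpha$ and $k_*$.

\subsection{Proof of Proposition~\ref{prop:flat}}

Since $w$ is adapted, the closed form $w^\perp\cdot\dd k$ has zero integral along each component of $\cF(\alpha_0,E_0)$. It is thus exact on a tubular neighborhood of this curve. Using a cut-off, we find a smooth real $\Gamma_0$-periodic function $\zeta$ such that
\[
\varphi(k)=\zeta(k)-w^\perp\cdot k
\]
is locally constant on a periodic neighborhood $U$ of the Fermi curve. We choose $I_0$ so small that the compact set $\cK=\bigcup_{E\in I_0}\cF(\alpha_0,E)$ is contained in $U$.

Let $\psi$ be a normalized eigenvector of $\sM(k_*)$ with eigenvalue $E\in I_0$. We call a family of symbols $r\in\cC_0$, depending on $E\in I_0$ and on small $\delta$, \emph{remote} if it is bounded in $C^\infty$ and vanishes on a fixed neighborhood of $\cK$. We claim that
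\begin{equation}\label{eq:remote}
\|\varrho(r)\psi\|=\cO(|\delta|^L)\qquad\text{for every remote $r$ and every $L$.}
\end{equation}

Indeed, on the support of $r$, the spectrum of $\sM_0-E$ avoids a fixed interval $(-\epsilon,\epsilon)$. Take a smooth function $f$ with $f(x)=1/x$ for $|x|\geq\epsilon$, and put $A=r\,f(\sM_0-E)$. Then $A$ is remote and $A(\sM_0-E)=r$. By \eqref{eq:moyal},
\[
A\#(\sM_0-E)=r+\delta r',\qquad r'(k)=\sum_{n\in F}\frac{A(k-\pi\delta n^\perp)-A(k)}{\delta}\,M_n(k),
\]
and $r'$ is remote. Applying $\varrho$ and evaluating on $\psi$, we get
\[
\varrho(r)\psi=-\delta\,\varrho(r')\psi .
\]
After $L$ iterations, we obtain \eqref{eq:remote}.

Now $\zeta\in\cC_0$, by Subsection~\ref{subsec:alg}. Using \eqref{eq:moyal} and $w^\perp\cdot n^\perp=w\cdot n$, we find
\[
\sM_0\#\zeta-\zeta\#\sM_0=-2\ii\pi\delta\,\partial_w\sM_0+r,
\]
where
\[
r(k)=\sum_{n\in F}\bigl(\varphi(k+\pi\delta n^\perp)-\varphi(k-\pi\delta n^\perp)\bigr)M_n(k).
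\]
This symbol is remote, because $\varphi$ is locally constant on $U$. The commutator $[\sM(k_*),\varrho(\zeta)]$ has zero expectation in the eigenvector $\psi$. Consequently, by \eqref{eq:remote},
\[
2\pi|\delta|\,\bigl|\langle\partial_w\sM(k_*)\psi,\psi\rangle\bigr|=\cO(|\delta|^{L+1}).
\]
The Feynman--Hellmann formula finishes the proof. \qed

\section{Closed orbits and the dimension of the spectrum}\label{sec:closed}

In this section, we assume that \eqref{eq:rot} holds.

\begin{lemma}\label{lem:closed}
If $\alpha$ is admissible and $E$ is regular, then all components of $\cF(\alpha,E)$ are closed.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:per}, the Fermi curve is invariant under an affine automorphism of $\R^2/\Gamma$ with linear part $g^T$. If there were an open component of class $w$, its image would be an open component of class $g^Tw$. We would then have $g^Tw=\pm w$. This is impossible, since $g$ has no real eigenvalue.
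\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
For $0<\sigma<1$, let $\mathcal U_\sigma$ be the set of $\alpha$ such that $\Sigma_\alpha$ is covered by finitely many open intervals $I_i$ with $\sum_i|I_i|^\sigma<\sigma$. All the spectra lie in $[-\|h\|,\|h\|]$, so $\mathcal U_\sigma$ is open by Lemma~\ref{lem:open}. We show that every admissible $\alpha_0$ is in its closure.

Cover the finitely many non-regular energies of $\alpha_0$ by open intervals with $\sum_i|I_i|^\sigma<\sigma/2$. The rest of $[-\|h\|,\|h\|]$ is a compact set $X$ of regular energies. By Lemma~\ref{lem:closed}, both $e_1$ and $e_2$ are adapted at each of them.

Let $\alpha=p/q$ run through an approximating sequence for $\alpha_0$. By Proposition~\ref{prop:flat} and compactness, there is a fixed neighborhood $X'$ of $X$ such that
\[
|\nabla E_j(k)|=\cO(q^{-L})\qquad\text{whenever $E_j(k)\in X'$ is simple.}
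\]
The functions $E_j$ are Lipschitz and periodic, and they are simple outside a discrete set. For large $q$, a band that meets $X$ therefore stays in $X'$ and has length $\cO(q^{-L})$.

There are at most $q$ such bands. If $L\sigma>1$, they can be covered by open intervals whose contribution to the sum is $\cO(q^{1-L\sigma})=o(1)$. Thus $\alpha\in\mathcal U_\sigma$ for large $q$.

By Baire's theorem, $\bigcap_{i\geq2}\mathcal U_{1/i}$ is a dense $G_\delta$ set. For $\alpha$ in this set, $\Sigma_\alpha$ has Hausdorff dimension zero. It has then measure zero and empty interior, and the remaining statements follow from Lemma~\ref{lem:noev}.
\end{proof}

\section{Open orbits and the opening of gaps}\label{sec:open}

Without symmetry, open curves do occur. We will first straighten them by a small change of the flux, and then show that further changes decrease their number. A descent on a number of zeros also appears in the construction of gaps by Goldstein and Schlag \cite{GS}.

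Throughout this section, $(v,w)$ is a basis of $\Z^2$, we write $k=sv+tw$, and we put
\[
K=1+2N\max_{n\in F}|n\cdot v| .
\]
The variables $s$ and $t$ are taken modulo $2\pi/b$. For admissible $\alpha$, let $Z(\alpha,E,t)$ be the number of real zeros of $s\mapsto D(sv+tw,E)$, counted with multiplicity. Let $\bar Z(\alpha,E)$ be the mean over $t$ of the number of distinct real zeros.

We call the pair $(\alpha,E)$ \emph{straight} if $\alpha$ is admissible and
\begin{equation}\label{eq:straight}
K|\partial_wD|<|\partial_vD|\qquad\text{on }\cF(\alpha,E).
\end{equation}
In this case the real zeros in $s$ are simple, and their number $m$ does not depend on $t$. We call $m$ the \emph{multiplicity} of the pair. We have $\bar Z=m$, and $m<K$ by Lemma~\ref{lem:per}. A straight pair has multiplicity zero exactly when $E\notin\Sigma_\alpha$.

\subsection{Existence of straight pairs}

We will use two standard facts from real algebraic geometry.
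\begin{enumerate}[i)]
\item A subset of $\R^3$ defined by polynomial equations of degree at most $d$ has at most $d(2d-1)^2$ connected components \cite{Mi}.
\item Connected semi-algebraic sets are connected by semi-algebraic arcs, a surjective semi-algebraic map has a semi-algebraic section, and semi-algebraic functions of one variable are piecewise analytic \cite{BCR}.
\end{enumerate}

\begin{lemma}\label{lem:straight}
Let $\alpha_0$, $E_0$, $w$ and $I_0$ be as in Proposition~\ref{prop:flat}. Along an approximating sequence for $\alpha_0$, the Lebesgue measure of
\[
\{E\in I_0:\ (\alpha,E)\text{ is not straight}\}
\]
tends to zero.
\end{lemma}

\begin{proof}
It suffices to consider energies that are regular for $\alpha$. If such an energy does not give a straight pair, then at least one of the following holds:
\begin{enumerate}[a)]
\item $K|\partial_wD|>|\partial_vD|$ on a whole component of $\cF(\alpha,E)$;
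\item $\partial_uD=0$ at some point of $\cF(\alpha,E)$, where $u=Kw+v$ or $u=Kw-v$.
\end{enumerate}

In case a), the component is locally a graph over $s$. Being compact, it meets the line $s=0$. The set of such energies thus has measure at most
\[
\sum_{j=1}^q\int_0^{2\pi/b}\mathbf 1_{I_0}\bigl(E_j(tw)\bigr)\,|\partial_wE_j(tw)|\,\dd t=\cO(q^{1-L}).
\]

In case b), we use the basis $(u,w)$ of $\Z^2$ and write $k=\xi u+\eta w$. For fixed $\eta$, the set
\[
W_\eta=\{(\xi,E):\ D=\partial_uD=0\}
\]
is defined by equations of degree $\cO(q)$ in $(\cos b\xi,\sin b\xi,E)$. It has therefore $\cO(q^3)$ components. Along an arc in $W_\eta$, we have $\partial_ED\,\dd E=0$, and $\partial_ED$ vanishes at only finitely many points of $W_\eta$, by Theorem~\ref{thm:crit}. So $E$ is constant on each component.

Let $B$ be the set of $(\eta,E)$ such that $E\in I_0$ is regular and $(\xi,E)\in W_\eta$ for some $\xi$. It is semi-algebraic in $(\cos b\eta,\sin b\eta,E)$, and it has $\cO(q^3)$ points above each $\eta$. Apart from finitely many points, $B$ is a finite disjoint union of analytic graphs $E=\lambda(\eta)$, on each of which $\xi=\xi(\eta)$ can be chosen analytic.

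On such a graph, $\lambda(\eta)=E_j(\xi(\eta)u+\eta w)$ is a simple eigenvalue and $\partial_uE_j=0$. Hence
\[
\lambda'(\eta)=\partial_wE_j=\cO(q^{-L}).
\]
The projection of $B$ on the energy axis has thus measure $\cO(q^{3-L})$. It remains to take $L=4$.
\end{proof}

\subsection{Stability of straight pairs}

The next lemma gives bounds at \emph{every} energy near a straight pair. The winding numbers in its proof play the role of the quantized acceleration of Avila \cite{Av}.

\begin{lemma}\label{lem:stable}
Suppose that $(\alpha_1,E_1)$ is straight with multiplicity $m$. Then there are open intervals $J_1\ni\alpha_1$ and $I_1\ni E_1$ such that, for all admissible $\alpha\in J_1$ and all $E\in I_1$:
\begin{enumerate}[\rm i)]
\item $Z(\alpha,E,t)\leq m$ for every real $t$;
\item if $E$ is regular for $\alpha$, then $w$ is adapted to $(\alpha,E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
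For $\varepsilon>0$, consider the segments
\[
Y_\pm=\{\pm\varepsilon v+\eta w:\ |\eta|\leq K\varepsilon\}.
\]
At $(\alpha_1,E_1)$, for real $k$ and $y\in Y_\pm$, Taylor's formula gives
\[
|\operatorname{Im}D(k+\ii y,E_1)|\geq\varepsilon\bigl(|\partial_vD|-K|\partial_wD|\bigr)(k,E_1)-C\varepsilon^2 .
\]
By \eqref{eq:straight}, the right-hand side is positive near the Fermi curve for small $\varepsilon$. Away from this curve, $|D|$ is bounded from below. We can therefore fix $\varepsilon$ such that
\begin{equation}\label{eq:nonzero}
D(k+\ii y,E)\neq0\qquad(k\in\R^2,\ y\in Y_+\cup Y_-)
\end{equation}
holds at $(\alpha_1,E_1)$. We also take $\varepsilon$ so small that the $m$ real zeros are the only zeros of $s\mapsto D(sv,E_1)$ with $|\operatorname{Im}s|<\varepsilon$.

Let $h^y=(\ee^{-y\cdot n}h_n)_n\in\cA$, whose symbol is $\sM(k+\ii y)$. By \eqref{eq:nonzero}, the symbol of $h^y-E_1$ at flux $\alpha_1$ has a smooth inverse in $\cC$. So $h^y-E_1$ is invertible for $*_{\alpha_1}$. By Lemma~\ref{lem:open} and compactness, $h^y-E$ is invertible for $*_\alpha$ for all $y\in Y_\pm$ and all $(\alpha,E)$ in a neighborhood of $(\alpha_1,E_1)$. In particular, \eqref{eq:nonzero} holds there whenever $\alpha$ is admissible.

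\medskip
\noindent\emph{Proof of} i). The functions
\[
\nu_\pm(\alpha,E)=-\ii N\,\tau\bigl((h^{\pm\varepsilon v}-E)^{-1}*_\alpha\partial_vh^{\pm\varepsilon v}\bigr)
\]
are continuous in this neighborhood. For admissible $\alpha$, \eqref{eq:trace} gives
\[
\nu_\pm=\frac1{\ii b}\Bigl\langle\frac{\partial_vD}{D}(\cdot\pm\ii\varepsilon v,E)\Bigr\rangle .
\]
This is the winding number of $s\mapsto D((s\pm\ii\varepsilon)v+tw,E)$ over one period, which is independent of $t$ by \eqref{eq:nonzero}.

By the argument principle, $\nu_--\nu_+$ is the number of zeros in the strip $|\operatorname{Im}s|<\varepsilon$, for every real $t$. It is an integer, and it equals $m$ at $(\alpha_1,E_1)$. After shrinking the neighborhood to a rectangle $J_1\times I_1$, it equals $m$ for all admissible $\alpha\in J_1$ and all $E\in I_1$. This proves i).

\medskip
\noindent\emph{Proof of} ii). We use the Ronkin function
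\[
\cN(y)=\bigl\langle\log|D(\cdot+\ii y,E)|\bigr\rangle\qquad(y\in\R^2).
\]
It is convex, and it is affine on each connected component of the set of $y$ for which $D(\cdot+\ii y,E)$ has no real zero \cite{FPT}. By \eqref{eq:nonzero}, it is affine on $Y_+$ and on $Y_-$. The points $\pm K\varepsilon w$ are midpoints of endpoints of these segments, so convexity yields
\begin{equation}\label{eq:convex}
\cN(K\varepsilon w)+\cN(-K\varepsilon w)\leq\cN(\varepsilon v)+\cN(-\varepsilon v).
\end{equation}

By Jensen's formula, the mean of $\log|D|$ over $\operatorname{Re}s$ is a convex piecewise affine function of $\operatorname{Im}s$, whose slope jumps by $b$ at each zero. There are $m$ zeros in the strip $|\operatorname{Im}s|<\varepsilon$. Averaging over $t$, we get
\[
\cN(\varepsilon v)+\cN(-\varepsilon v)-2\cN(0)\leq bm\varepsilon .
\]

Suppose that $w$ is not adapted. Then some open component meets every line parallel to $w$, so that $t\mapsto D(sv+tw,E)$ has a real zero for every real $s$. Jensen's formula in the variable $t$ gives
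\[
\cN(K\varepsilon w)+\cN(-K\varepsilon w)-2\cN(0)\geq bK\varepsilon .
\]
With \eqref{eq:convex}, we obtain $K\leq m$, a contradiction.
\end{proof}

\subsection{Decreasing the number of zeros}

We now use the absence of crossings along curves. A band that does not touch its neighbors has to turn back, and a real zero is lost at that energy.

\begin{lemma}\label{lem:drop}
Let $I$ be a bounded open interval and $m\geq1$. Suppose that $\alpha$ is admissible, that $b|I|>4\pi\|\partial_vh\|$, and that $Z(\alpha,E,t)\leq m$ for all $E\in I$ and all $t$. Then there are $\theta>0$ and a non-empty open interval $I'\subset I$ such that
\[
\bar Z(\alpha,E)\leq m-\theta\qquad(E\in I').
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:crit}, we can fix $t_0$ such that all eigenvalues are simple on the line $t=t_0$. We first find $E'\in I$ with $Z(\alpha,E',t_0)\leq m-1$.

If no function $s\mapsto E_j(sv+t_0w)$ takes the midpoint of $I$ as a value, we take $E'$ to be this midpoint. Otherwise, consider one that does. Its period is $2\pi/b$ and its derivative is bounded by $\|\partial_vh\|$, so its range is contained in $I$. Let $E^*\in I$ be its maximum, attained at $s^*$.

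For $E'$ slightly larger than $E^*$, the function $s\mapsto D(sv+t_0w,E')$ has no real zero near $s^*$, because $E^*$ is a simple eigenvalue at this point. By Rouch\'e's theorem, its real zeros lie near the other real zeros at energy $E^*$, and their number is at most the total multiplicity of the latter. Thus $Z(\alpha,E',t_0)\leq m-1$.

By Rouch\'e's theorem again, $Z\leq m-1$ for $(E,t)$ near $(E',t_0)$. Averaging over $t$ finishes the proof.
\end{proof}

This loss persists, on average, when the flux is changed again.

\begin{lemma}\label{lem:usc}
Let $f\geq0$ be continuous with compact support. Then
\[
\Phi(\alpha)=\int_\R f(E)\,\bar Z(\alpha,E)\,\dd E
\]
is upper semi-continuous on the set of admissible fluxes.
\end{lemma}

\begin{proof}
For all but finitely many $t$, the eigenvalues are simple for every $s$. The change of variable $E=E_j(sv+tw)$ gives
\[
\Phi(\alpha)=\frac{2\pi N}{q}\Bigl\langle\sum_{j=1}^qf(E_j)\,|\partial_vE_j|\Bigr\rangle .
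\]
For $T>0$, we introduce the time average of the velocity and the corresponding functional,
\[
\sY_T=\frac1T\int_0^T\ee^{\ii\lambda\sM}(\partial_v\sM)\,\ee^{-\ii\lambda\sM}\,\dd\lambda,\qquad
\Phi_T(\alpha)=\frac{2\pi N}{q}\bigl\langle\Tr\bigl(f(\sM)|\sY_T|\bigr)\bigr\rangle .
\]
In an orthonormal eigenbasis of $\sM(k)$, the diagonal entries of $\sY_T$ are $\partial_vE_j$. Hence $\Phi\leq\Phi_T$. When the eigenvalues are simple, the other entries tend to zero as $T\to\infty$. By dominated convergence, $\Phi=\inf_T\Phi_T$.

It remains to see that $\Phi_T$ is continuous. The norms of $\sM$ and $\partial_v\sM$ are bounded uniformly in $\alpha$ and $k$. By the Weierstrass theorem, $f(\sM)|\sY_T|$ is a limit of polynomials in these two matrices, uniformly in $\alpha$ and $k$. By \eqref{eq:trace}, the mean normalized trace of such a polynomial is the value of $\tau$ on the corresponding $*_\alpha$-polynomial in $h$ and $\partial_vh$. This value is continuous in $\alpha$.
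\end{proof}

\subsection{Proof of Theorem~\ref{thm:cantor}}

Let $J$ and $I$ be non-empty open intervals. We prove that there are $\alpha\in J$ and $E\in I$ with $E\notin\Sigma_\alpha$.

Choose an admissible $\alpha_0\in J$, a regular energy $E_0\in I$ and an adapted vector $w$. Complete $w$ to a basis $(v,w)$ of $\Z^2$, which is fixed from now on. By Lemma~\ref{lem:straight}, the rectangle $J\times I$ contains straight pairs. Let $(\alpha_1,E_1)$ be one with the smallest multiplicity $m$. We have to show that $m=0$.

Suppose that $m\geq1$, and take a bounded rectangle $J_1\times I_1\subset J\times I$ as in Lemma~\ref{lem:stable}. Choose an admissible $\alpha_2\in J_1$ with a denominator so large that Lemma~\ref{lem:drop} applies to $I_1$. We get $\theta>0$ and an open interval $I'\subset I_1$ on which $\bar Z(\alpha_2,\cdot)\leq m-\theta$.

Choose $E_2\in I'$ regular for $\alpha_2$. By ii) in Lemma~\ref{lem:stable}, the same vector $w$ is adapted to $(\alpha_2,E_2)$. Proposition~\ref{prop:flat} then provides an interval $I_2$ around $E_2$. Take a continuous function $f\geq0$ supported in $I'\cap I_2$, with $\int f=1$, so that
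\[
\Phi(\alpha_2)\leq m-\theta .
\]

Let $\alpha$ run through an approximating sequence for $\alpha_2$. By Lemma~\ref{lem:straight}, the pair $(\alpha,E)$ is straight for all $E\in I_2$ outside a set of measure $o(1)$. By the minimality of $m$, we have $\bar Z(\alpha,E)\geq m$ at those of these energies that lie in the support of $f$. Consequently,
\[
\liminf\Phi(\alpha)\geq m,
\]
which contradicts Lemma~\ref{lem:usc}. Thus $m=0$ and $E_1\notin\Sigma_{\alpha_1}$.

We have shown that, for every non-empty open interval $I$, the set $\{\alpha:I\not\subset\Sigma_\alpha\}$ is dense. It is open by Lemma~\ref{lem:open}. Intersecting these sets over the intervals with rational endpoints, we obtain a dense $G_\delta$ set of fluxes for which $\Sigma_\alpha$ has empty interior. By Lemma~\ref{lem:noev}, $\Sigma_\alpha$ is then a Cantor set. \qed

\begin{thebibliography}{99}

\bibitem{Av} A. Avila, Global theory of one-frequency Schr\"odinger operators. Acta Math. 215 (2015), 1--54.

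\bibitem{AJ} A. Avila, S. Jitomirskaya, The Ten Martini Problem. Ann. of Math. 170 (2009), 303--342.

\bibitem{AJM} A. Avila, S. Jitomirskaya, C. A. Marx, Spectral theory of extended Harper's model and a question by Erd\H{o}s and Szekeres. Invent. Math. 210 (2017), 283--339.

\bibitem{AK} A. Avila, R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles. Ann. of Math. 164 (2006), 911--940.

\bibitem{Az} M. Ya. Azbel, Energy spectrum of a conduction electron in a magnetic field. Sov. Phys. JETP 19 (1964), 634--645.

\bibitem{BHJ} S. Becker, R. Han, S. Jitomirskaya, Cantor spectrum of graphene in magnetic fields. Invent. Math. 218 (2019), 979--1041.

\bibitem{BJK} S. Becker, S. Jitomirskaya, I. Krasovsky, Hidden singularity and fractal dimensions for extended Harper operators. arXiv:2610.35822.

\bibitem{Be} J. Bellissard, Lipshitz continuity of gap boundaries for Hofstadter-like spectra. Comm. Math. Phys. 160 (1994), 599--613.

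\bibitem{BS} J. Bellissard, B. Simon, Cantor spectrum for the almost Mathieu equation. J. Funct. Anal. 48 (1982), 408--419.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{CEY} M.-D. Choi, G. A. Elliott, N. Yui, Gauss polynomials and the rotation algebra. Invent. Math. 99 (1990), 225--246.

\bibitem{DFG} D. Damanik, J. Fillman, P. Gohlke, Spectral characteristics of Schr\"odinger operators generated by product systems. arXiv:2203.11739.

\bibitem{DS} F. Delyon, B. Souillard, Remark on the continuity of the density of states of ergodic finite difference operators. Comm. Math. Phys. 94 (1984), 289--291.

\bibitem{FS} M. Faust, F. Sottile, Critical points of discrete periodic operators. arXiv:2206.13649.

\bibitem{FPT} M. Forsberg, M. Passare, A. Tsikh, Laurent determinants and arrangements of hyperplane amoebas. Adv. Math. 151 (2000), 45--70.

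\bibitem{GJY1} L. Ge, S. Jitomirskaya, J. You, The Robust Ten Martini Problem. arXiv:2609.15812.

\bibitem{GJY2} L. Ge, S. Jitomirskaya, J. You, The Supercritical Ten Martini Problem. arXiv:2611.13068.

\bibitem{GS} M. Goldstein, W. Schlag, On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations. Ann. of Math. 173 (2011), 337--475.

\bibitem{HSY} R. Han, W. Schlag, F. Yang, Cantor spectrum at a fixed Diophantine frequency. arXiv:2611.31904.

\bibitem{HS2} B. Helffer, J. Sj\"ostrand, Analyse semi-classique pour l'\'equation de Harper. II: comportement semi-classique pr\`es d'un rationnel. M\'em. Soc. Math. France 40 (1990).

\bibitem{HS3} B. Helffer, J. Sj\"ostrand, Semi-classical analysis for Harper's equation. III: Cantor structure of the spectrum. M\'em. Soc. Math. France 39 (1989).

\bibitem{Ho} D. R. Hofstadter, Energy levels and wave functions of Bloch electrons in rational and irrational magnetic fields. Phys. Rev. B 14 (1976), 2239--2249.

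\bibitem{La} Y. Last, Zero measure spectrum for the almost Mathieu operator. Comm. Math. Phys. 164 (1994), 421--432.

\bibitem{LS} Y. Last, M. Shamis, Zero Hausdorff dimension spectrum for the almost Mathieu operator. Comm. Math. Phys. 348 (2016), 729--750.

\bibitem{LYZ} X. Li, J. You, Q. Zhou, Cantor spectrum for typical analytic one-frequency Schr\"odinger operators. arXiv:2612.44493.

\bibitem{Mi} J. Milnor, On the Betti numbers of real varieties. Proc. Amer. Math. Soc. 15 (1964), 275--280.

\bibitem{Pu} J. Puig, Cantor spectrum for the almost Mathieu operator. Comm. Math. Phys. 244 (2004), 297--309.

\bibitem{Wi} M. Wilkinson, Critical properties of electron eigenstates in incommensurate systems. Proc. Roy. Soc. London Ser. A 391 (1984), 305--350.

\end{thebibliography}

\end{document}
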